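\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{url,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\po}{\mathbb{P}}
\newcommand{\qo}{\mathbb{Q}}
\newcommand{\lo}{\mathbb{L}}
\newcommand{\ko}{\mathbb{K}}
\newcommand{\fo}{\mathbb{F}}
\newcommand{\so}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\power}{\mathcal{P}}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Add}{Add}

\title{Prescribing the normal measures\\ over an arbitrary ground model}
\author{Claude}
\date{Autonomous unpublished manuscript}

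\begin{document}
\maketitle

\begin{abstract}
Let $\kappa$ be $\lambda$-supercompact, and assign to each normal fine measure $U$ on $\power_\kappa(\lambda)$ an arbitrary cardinal $\tau(U)$, possibly $0$. We construct a forcing extension in which each $U$ has exactly $\tau(U)$ lifts, and $\power_\kappa(\lambda)$ carries no other normal fine measures. The ground model is arbitrary, and under GCH all cofinalities are preserved. This gives a Friedman--Magidor theorem for supercompactness measures, from $\lambda$-supercompactness alone. For $\lambda=\kappa$ it extends a theorem of Kaplan, and shows that any measurable cardinal can be forced to carry a unique normal measure, with no appeal to inner models or to the Ultrapower Axiom. We also prove in ZFC that if all normal measures on $\kappa$ have the same ultrapower, then there are at most $2^\kappa$ of them. This refutes a conjecture of Kaplan.
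\end{abstract}

How many normal measures can a large cardinal carry? For a measurable cardinal $\kappa$, the number is $1$ in $L[U]$, and it is the maximal number $2^{2^\kappa}$ in the model of Kunen and Paris \cite{KP}. Friedman and Magidor \cite{FM} realized every value between $1$ and $\kappa^{++}$ by forcing over $L[U]$. Kaplan then found a version of their theorem which applies to every ground model. Here and below, a \emph{lift} of a normal measure $U\in V$ is a normal measure of a forcing extension which includes $U$.

\begin{theorem}[Kaplan, {\cite[Theorem 0.2]{Kap}}]\label{thm:kaplan}
Let $\kappa$ be measurable and $\tau\leq\kappa^+$. In some forcing extension preserving $\kappa$ and $\kappa^+$, each normal measure of $V$ on $\kappa$ has exactly $\tau$ lifts, these lifts share one ultrapower, and there are no further normal measures on $\kappa$. Under GCH the forcing preserves cardinals.
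\end{theorem}

Two problems remained. The first is that Theorem \ref{thm:kaplan} multiplies all the measures of the ground model, and cannot select among them. To end up with few measures, one has to start with few. For this reason, the results of Gitik--Kaplan \cite{GK} and Apter--Kaplan--Poveda \cite{AKP} on the number of normal measures at the level of supercompactness assume consequences of Goldberg's Ultrapower Axiom (UA), such as the uniqueness of the normal measure of Mitchell order $0$. It is not known whether UA is consistent with a supercompact cardinal.

The second problem is to prove a Friedman--Magidor theorem for normal fine measures on $\power_\kappa(\lambda)$, where $\lambda>\kappa$. It was posed in \cite{FM} and repeated as \cite[Question 5.6]{Kap}. The closest forcing result that we know of is due to Apter, Cummings and Hamkins \cite{ACH}, who obtained exactly $\lambda^+$ such measures for regular $\lambda$ by collapsing cardinals. Under UA and GCH these measures are linearly ordered by the Mitchell order \cite{GolBook}.

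Our main theorem solves both problems. From now on, a \emph{normal measure on $\power_\kappa(\lambda)$} is a normal, fine, $\kappa$-complete ultrafilter. When $\lambda=\kappa$, we identify these with the normal measures on $\kappa$.

\begin{theorem}\label{thm:main}
Let $\kappa$ be $\lambda$-supercompact, where $\lambda=\lambda^{<\kappa}$. Let $\tau$ be any function assigning a cardinal, possibly $0$, to each normal measure on $\power_\kappa(\lambda)$. There is a forcing extension, preserving the cardinals in $[\kappa,\lambda^+]$, in which:
\begin{enumerate}
\item The lifts of each normal measure $U\in V$ on $\power_\kappa(\lambda)$ can be listed without repetitions as $\la U^*_\eta\colon\eta<\tau(U)\ra$. Their ultrapower embeddings extend $j_U$.
\item There are no other normal measures on $\power_\kappa(\lambda)$.
\end{enumerate}
For any given regular $\chi<\kappa$, the forcing can be taken $\chi$-directed closed. If GCH holds in $V$, it preserves all cofinalities. If moreover $\lambda$ is regular and all values of $\tau$ are at most $\lambda^{++}$, it preserves GCH.
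\end{theorem}

The assumption $\lambda=\lambda^{<\kappa}$ loses no generality, since the normal measures on $\power_\kappa(\lambda)$ correspond bijectively to those on $\power_\kappa(\lambda^{<\kappa})$. Thus we obtain the following, for all $\lambda$ and all $\tau$.

\begin{corollary}\label{cor:number}
Assume GCH, let $\lambda\geq\kappa$ be any cardinal such that $\kappa$ is $\lambda$-supercompact, and let $\tau\geq1$ be any cardinal. In a cofinality-preserving extension, $\power_\kappa(\lambda)$ carries exactly $\tau$ normal measures.
\end{corollary}

The directed closure lets us preserve a supercompact cardinal below $\kappa$. The next statement was proved in \cite{AKP} for $\tau\leq\kappa^{++}$, assuming GCH and that $\kappa$ has a unique normal measure to begin with.

\begin{corollary}\label{cor:above}
Let $\delta$ be supercompact, let $\kappa$ be the least measurable above $\delta$, and let $\tau\geq 1$. In some forcing extension, $\delta$ is supercompact, $\kappa$ is the least measurable above $\delta$, and $\kappa$ carries exactly $|\tau|$ normal measures.
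\end{corollary}

The construction is also compatible with a failure of GCH at $\kappa$. In that setting it controls all degrees of supercompactness up to $\lambda$ at once. For example, a $\kappa^+$-supercompact cardinal $\kappa$ can carry a unique normal measure.

\begin{theorem}\label{thm:notGCH}
Assume GCH. Let $\kappa$ be $\lambda$-supercompact, $\cf(\lambda)\geq\kappa$, and let $\tau\geq1$ be a cardinal. In a cofinality-preserving extension, $2^\kappa=\lambda^+$ and, for every cardinal $\nu\in[\kappa,\lambda]$, $\power_\kappa(\nu)$ carries exactly $\tau$ normal measures.
\end{theorem}

For $\lambda=\kappa$, we can follow our forcing with Kaplan's and retain his conclusion about ultrapowers. Theorem \ref{thm:kaplan} is the case of a constant function $\tau\leq\kappa^+$ in the next result.

\begin{theorem}\label{thm:same}
Let $\kappa$ be measurable, and let $\tau$ assign a cardinal to each normal measure on $\kappa$. In some forcing extension preserving $\kappa$ and $\kappa^+$, clauses 1 and 2 of Theorem \ref{thm:main} hold for $\lambda=\kappa$, and the lifts of $U$ share one ultrapower whenever $\tau(U)\leq\kappa^+$. Under GCH the forcing preserves cardinals.
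\end{theorem}

Kaplan asked whether GCH is consistent with $\kappa^{++}$ normal measures on $\kappa$ and only one normal ultrapower, and conjectured that it is \cite[Question 5.1]{Kap}. The answer is negative. Hence the bound $\kappa^+$ in Theorems \ref{thm:kaplan} and \ref{thm:same} is optimal for extensions satisfying $2^\kappa=\kappa^+$.

\begin{theorem}\label{thm:bound}
Let $\lambda=\lambda^{<\kappa}$. If all normal measures on $\power_\kappa(\lambda)$ have the same ultrapower, then there are at most $2^\lambda$ of them.
\end{theorem}

The proof of Theorem \ref{thm:main} uses no fusion, and it does not analyze how embeddings of the extension restrict to $V$. We add $\lambda^+$ generic functions $X_\beta$ with values in $\{0,1\}$. Any normal measure $W$ picks a value for each of them, and so defines a function $x_W\colon\lambda^+\to2$. A generic object, which we call a \emph{lock}, lists small partial functions $d_\zeta$ and sets $Y_\zeta$, and it enforces the rule
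\[
\text{if } d_\zeta\subseteq x_W\text{, then }Y_\zeta\text{ has measure one for }W.
\]
This destroys all normal measures. We then add the desired measures back, without adding $\lambda$-sequences. Any other measure $W$ is ruled out by genericity: some $d_\zeta$ guesses $x_W$, while $Y_\zeta$ is null for $W$.

Several ingredients have classical sources. Destroying a large cardinal property and resurrecting it by distributive forcing goes back to Kunen \cite{Kun}. Lifting an embedding through a sequence of partial master conditions is Magidor's technique \cite{Mag}. Locks are related to the colorings of ladder systems in Shelah's work on uniformization (see \cite{She}), and the preparation uses Woodin's fast function.

The paper is organized as follows. Section \ref{sec:locks} introduces locks. In Section \ref{sec:prep} we prepare the ground model, and in Section \ref{sec:open} we add the desired measures. Section \ref{sec:class} shows that there are no others, and proves Theorems \ref{thm:main} and \ref{thm:notGCH} and the two corollaries. Theorems \ref{thm:same} and \ref{thm:bound} are proved in Section \ref{sec:same}. Section \ref{sec:questions} lists some questions.

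We write $p\leq q$ when $q$ is the stronger condition. The terms $\theta$-closed, $\theta$-directed closed and $\theta$-distributive refer to fewer than $\theta$ conditions or dense open sets. A poset is $\theta$-strategically closed if the player who moves at even and limit stages can keep an increasing sequence going for $\theta$ rounds. We use the standard facts on Easton iterations and on lifting embeddings from \cite{Cum}.

\section{Locks}\label{sec:locks}

Throughout this section, $\chi<\mu\leq\lambda$ are infinite cardinals, $\chi$ and $\mu$ are regular, $\lambda^{<\mu}=\lambda$, and $\theta=\lambda^+$. We treat two cases together.
\begin{description}
\item[Case A.] $\mu=\lambda$, and $Z$ is the set of nonzero ordinals below $\lambda$.
\item[Case B.] $\mu$ is inaccessible, and $Z=\power_\mu(\lambda)\setminus\{\emptyset\}$.
\end{description}
Case A will serve to preserve GCH. In both cases $\mu^{<\mu}=\mu$, and $Z$ is a cofinal subset of $\power_\mu(\lambda)$ of size $\lambda$, closed under nonempty unions of fewer than $\mu$ members. Also, for $u\in Z$, the set $Z_u=\{z\in Z\colon z\subseteq u\}$ has size less than $\mu$.

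We define systems and their posets by simultaneous recursion on the length.

\begin{definition}\label{def:system}
A \textbf{system} $\ell$ consists of an ordinal $\xi\leq\theta$, its length, and a sequence $\la(d_\zeta,\dot Y_\zeta)\colon\zeta\in S\ra$, where $S\subseteq\xi$ is a set of ordinals of cofinality $\chi$ and, for $\zeta\in S$:
\begin{itemize}
\item $d_\zeta$ is a function into $2$, whose domain is a cofinal subset of $\zeta$ of order type $\chi$;
\item $\dot Y_\zeta$ is a $\qo(\ell\uhr\zeta)$-name consisting of pairs $(\check z,p)$ with $z\in Z$.
\end{itemize}
Let $p=(x^p,f^p)$ be a pair of partial functions of size less than $\mu$,
\[
x^p\colon\xi\times Z\rightharpoonup2,\qquad f^p\colon\xi\times\lambda\rightharpoonup\mu .
\]
We refer to first coordinates as \textbf{rows}, and write $p\uhr\zeta$ for the restriction of $p$ to the rows below $\zeta$. A set $z\in Z$ is \textbf{$\zeta$-closed in $p$} if $f^p(\zeta,\alpha)$ is defined and belongs to $z$ for every $\alpha\in z$.

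The poset $\qo(\ell)$ consists of those $p$ such that, whenever $\zeta\in S$ and $z$ is $\zeta$-closed in $p$, at least one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $x^p(\beta,z)=1-d_\zeta(\beta)$ for some $\beta\in\dom(d_\zeta)$;
\item $p\uhr\zeta$ is a condition of $\qo(\ell\uhr\zeta)$ which forces $\check z\in\dot Y_\zeta$.
\end{enumerate}
It is ordered by inclusion. Inclusions and unions of pairs are taken coordinatewise.
\end{definition}

When $\ell$ is understood, we write $\qo=\qo(\ell)$ and $\qo_\zeta=\qo(\ell\uhr\zeta)$. Both (a) and (b) pass to stronger conditions. By induction on the rows, this gives the following test.

\begin{quote}
$(*)$ A pair $q$ of partial functions as above is a condition provided that, for every $\zeta\in S$ and every $z$ which is $\zeta$-closed in $q$, either (a) holds for $q$, or $z$ is $\zeta$-closed in some condition $p\subseteq q$.
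\end{quote}
In particular, fewer than $\mu$ undefined entries of $x^p$ can be filled in arbitrarily.

\begin{definition}
A function $y\colon\xi\to2$ \textbf{evades} a system of length $\xi$ if, for each $\zeta\in S$, the set $\{\beta\in\dom(d_\zeta)\colon y(\beta)\neq d_\zeta(\beta)\}$ is unbounded in $\zeta$. A system of length less than $\theta$ is a \textbf{lock} if some function evades it. A system of length $\theta$ is a lock if all its proper initial segments are locks.

A condition $p\in\qo(\ell)$ is \textbf{flat} if there are $a^p\subseteq\xi$ and $u^p\in Z$ such that $\dom(x^p)=a^p\times Z_{u^p}$, $\dom(f^p)=a^p\times u^p$, and $\dom(d_\zeta)\subseteq a^p$ for all $\zeta\in a^p\cap S$.
\end{definition}

\begin{lemma}\label{lem:Q}
Let $\ell$ be a lock of length $\xi$.
\begin{enumerate}
\item For $\zeta\leq\xi$, $\qo_\zeta$ is a complete suborder of $\qo$.
\item The flat conditions $q$ are dense. We may require $a^q$ and $u^q$ to include given subsets of $\xi$ and $\lambda$ of size less than $\mu$.
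\item Every directed family of fewer than $\mu$ flat conditions has a flat upper bound.
\item Two flat conditions which agree wherever both are defined are compatible. Consequently, $\qo$ is $\mu^+$-c.c.
\end{enumerate}
\end{lemma}

\begin{proof}
For clause 1, if $p\in\qo$ and $r\in\qo_\zeta$ extends $p\uhr\zeta$, then $r\cup p$ is a condition by $(*)$.

For clause 2, fix $p$. Choose $a\subseteq\xi$ of size less than $\mu$ and $u\in Z$, including the given sets, such that $\dom(x^p)\subseteq a\times Z_u$, $\dom(f^p)\subseteq a\times u$, and $\dom(d_\zeta)\subseteq a$ for $\zeta\in a\cap S$. This is possible since $\chi<\mu$ and $\mu$ is regular. Extend $x^p$ to $a\times Z_u$ arbitrarily, and extend $f^p$ to $a\times u$ using a value in $\mu\setminus u$. No new set becomes $\zeta$-closed, so $(*)$ applies.

We prove clauses 3 and 4 together. Let $\mathcal F$ be either a directed family as in clause 3 or a pair as in clause 4. We may assume that $\mathcal F$ and its members are nonempty. Let $a=\bigcup_{p\in\mathcal F}a^p$ and $u=\bigcup_{p\in\mathcal F}u^p$. Call $z\in Z_u$ \emph{new} if $z\not\subseteq u^p$ for all $p\in\mathcal F$. Fix $y$ evading an initial segment of $\ell$ whose length exceeds every member of $a$. Obtain $q$ from $\bigcup\mathcal F$ by setting $x^q(\beta,z)=y(\beta)$ for all $\beta\in a$ and all new $z$.

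Suppose that $\zeta\in S$ and $z$ is $\zeta$-closed in $q$. Then $\zeta\in a$ and $z\subseteq u$. If $z$ is new, (a) holds because $\dom(d_\zeta)\subseteq a$. Otherwise, there is $p\in\mathcal F$ with $\zeta\in a^p$ and $z\subseteq u^p$. This is clear if $\mathcal F$ is directed, or if $\zeta$ is a row of both members of the pair. If $\zeta$ is a row of only one member $p$ of the pair, then $f^q(\zeta,\cdot)$ has domain $u^p$, so again $z\subseteq u^p$. Hence $z$ is $\zeta$-closed in $p$. By $(*)$, $q$ is a condition, and it is flat when $\mathcal F$ is directed. The chain condition follows from $\mu^{<\mu}=\mu$ and the $\Delta$-system lemma.
\end{proof}

Whenever $\qo$ occurs in an iteration, we use its dense set of flat conditions. Thus it is $\mu$-directed closed and preserves cofinalities. A generic $g\subseteq\qo$ yields total functions $X_\beta\colon Z\to2$ and $F_\beta\colon\lambda\to\mu$, read off from row $\beta$ of the two coordinates. Write $Y_\zeta=(\dot Y_\zeta)_g$. By Definition \ref{def:system}, for every $\zeta\in S$,
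\begin{equation}\label{eq:lock}
\{z\in Z\colon F_\zeta[z]\subseteq z\text{ and }X_\beta(z)=d_\zeta(\beta)\text{ for all }\beta\in\dom(d_\zeta)\}\subseteq Y_\zeta .
\end{equation}

The lock itself will be generic.

\begin{definition}
$\lo$ is the poset of locks of successor length less than $\theta$, ordered by end-extension.
\end{definition}

Note that a lock can always be lengthened without enlarging $S$.

\begin{lemma}\label{lem:glue}
Let $\ell$ be a system of limit length $\zeta<\theta$ whose proper initial segments are locks.
\begin{enumerate}
\item If some closed unbounded subset of $\zeta$ is disjoint from $S$, then $\ell$ is a lock. This is always the case when $\cf(\zeta)\leq\chi$.
\item If $\cf(\zeta)=\chi$, then every system of length $\zeta+1$ which end-extends $\ell$ is a lock.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\subseteq\zeta\setminus S$ be closed and unbounded, with $0\in e$. For consecutive points $\gamma<\gamma'$ of $e$, let $y$ agree on $[\gamma,\gamma')$ with a function evading $\ell\uhr\gamma'$. Every member of $S$ lies strictly inside one of these intervals, so $y$ evades $\ell$. If $\cf(\zeta)\leq\chi$, we can take for $e$ the closure in $\zeta$ of a cofinal set of nonlimit ordinals of order type $\cf(\zeta)$.

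For clause 2 we may assume that the longer system has an entry at $\zeta$. Change $y$ on $\dom(d_\zeta)$ so that it disagrees with $d_\zeta$ everywhere. For $\sigma\in S\cap\zeta$, the set $\dom(d_\zeta)\cap\sigma$ has size less than $\chi$, so it is bounded in $\sigma$. Hence the modified function still evades $\ell$.
\end{proof}

\begin{lemma}\label{lem:L}
$\lo$ is $\chi$-directed closed and $\theta$-strategically closed, and it adds a lock $L$ of length $\theta$. If $g\subseteq\qo(L)$ is generic over $V[L]$, then $V[L][g]$ has a forcing extension with no new $\lambda$-sequences of ordinals which contains a club $E\subseteq\theta$ disjoint from the set $S$ of $L$.
\end{lemma}

\begin{proof}
Directed subsets of $\lo$ are chains, so the directed closure follows from Lemma \ref{lem:glue}(1).

Let $\mathbb D$ consist of the pairs $(\ell,e)$ such that $\ell\in\lo$, $e$ is a closed set of ordinals disjoint from the set $S$ of $\ell$, and $\ell$ has length $\max(e)+1$. Order $\mathbb D$ by end-extension in both coordinates. It is $\theta$-closed: at a limit $\zeta$, apply Lemma \ref{lem:glue}(1), leave $\zeta$ out of $S$, and put it into $e$. Moreover, if $(\ell,e)\in\mathbb D$ and $\ell'\geq\ell$, then some $(\ell'',e')\geq(\ell,e)$ has $\ell''\geq\ell'$: lengthen $\ell'$ by one, and put the new row into $e$. Keeping such sets $e$ on the side is a strategy witnessing the strategic closure of $\lo$.

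In $V[L]$, let $\mathbb E$ be the poset of closed bounded subsets of $\theta\setminus S$, ordered by end-extension. Then $\mathbb D$ is dense in $\lo*\dot{\mathbb E}$. Let $E$ be the club added by $\mathbb E$ over $V[L][g]$, so that $V[L][g][E]=V[L][E][g]$. The model $V[L][E]$ has the same $\lambda$-sequences of ordinals as $V$, and the $\Delta$-system argument shows that $\qo(L)$ is $\mu^+$-c.c.\ there. So every $\lambda$-sequence of ordinals in $V[L][E][g]$ has a $\qo(L)$-name of size $\lambda$, and this name belongs to $V[L]$.
\end{proof}

If $2^\lambda=\theta$, then $\lo$ and $\qo(L)$ have size $\theta$. In that case $\lo*\dot\qo$ preserves cofinalities and $2^\lambda=\theta$, and in Case A it does not change the continuum function.

\section{The preparation}\label{sec:prep}

Until the end of the proof of Theorem \ref{thm:class}, we assume that $\kappa$ is $\lambda$-supercompact, $\lambda^{<\kappa}=\lambda$ and $2^\lambda=\lambda^+=\theta$. Fix a regular $\chi<\kappa$, and fix one of the two cases. In Case A we assume $\lambda^{<\lambda}=\lambda$ and put $\mu=\lambda$. In Case B we put $\mu=\kappa$.

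Let $\fo$ be Woodin's fast function forcing above $\chi$ (see \cite{HamLottery}). Its conditions are the partial functions $p\colon\kappa\rightharpoonup\kappa$ of size less than $\kappa$ such that each $\gamma\in\dom(p)$ is an inaccessible above $\chi$ with $p[\gamma]\subseteq\gamma$ and $|p\uhr\gamma|<\gamma$. The order is inclusion. This poset has size $\kappa$ and is $\chi$-directed closed, and under GCH it preserves cofinalities and GCH. Above a condition $\{(\gamma,\nu)\}$, it is the product of its part below $\gamma$ and a poset which is closed up to the least inaccessible above $\max\{\gamma,\nu\}$. It follows that $\fo$ preserves our assumptions on cardinal arithmetic. Let $\varphi$ be the generic function.

\begin{lemma}[Woodin; see \cite{HamLottery}]\label{lem:fast}
Let $U\in V$ be a normal measure on $\power_\kappa(\lambda)$, and let $\nu\leq\theta$ satisfy $\max\{\kappa,\nu\}\geq\lambda$. Then $U$ has a lift $U'\in V[\varphi]$ such that $j_{U'}$ extends $j_U$ and $j_{U'}(\varphi)(\kappa)=\nu$.
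\end{lemma}

\begin{proof}
Above $\{(\kappa,\nu)\}$, the poset $j_U(\fo)$ is the product of $\fo$ and a $\theta$-closed tail. The ultrapower contains at most $|j_U(2^\kappa)|=\theta$ dense subsets of the tail, and it is closed under $\lambda$-sequences. So we can build in $V$ a generic $\varphi'$ for the tail over the ultrapower. Lift $j_U$ by sending $\varphi$ to $\varphi\cup\{(\kappa,\nu)\}\cup\varphi'$, and derive $U'$ from the seed $j_U[\lambda]$.
\end{proof}

Let $\la U_k\colon k\in I\ra$ be any set-indexed family of normal measures on $\power_\kappa(\lambda)$, with repetitions allowed. Apply Lemma \ref{lem:fast} to each of them with $\nu=\lambda$. To simplify the notation, we now write $V$ for $V[\varphi]$ and $U_k$ for $U_k'$. Thus the ultrapower embeddings $j_k=j_{U_k}$ satisfy
\[
j_k(\varphi)(\kappa)=\lambda\qquad(k\in I).
\]

Let $\po$ be the following Easton support iteration of length $\kappa$. For $\alpha\in\dom(\varphi)$, put $\lambda_\alpha=\varphi(\alpha)$, and let $\mu_\alpha$ be $\lambda_\alpha$ in Case A and $\alpha$ in Case B. Suppose that in $V^{\po_\alpha}$ the cardinal $\alpha$ is inaccessible, $\lambda_\alpha\geq\alpha$, and $\chi,\mu_\alpha,\lambda_\alpha$ satisfy the assumptions of Section \ref{sec:locks}. Then we force at stage $\alpha$ with the poset $\lo*\dot\qo$ defined from these parameters. All other stages are trivial.

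The iteration $\po$ is $\chi$-directed closed, $\kappa$-c.c., and of size $\kappa$. For $\alpha\in\dom(\varphi)$ we have $|\po_\alpha|\leq\alpha$, and stage $\alpha$ is $\alpha$-strategically closed. Under GCH each stage preserves cofinalities, by the last paragraph of Section \ref{sec:locks}. The usual factoring argument then shows that $\po$ preserves cofinalities, and in Case A also GCH.

Let $G\subseteq\po$ be generic. Let $L*g$ be generic over $V[G]$ for the poset $\lo*\dot\qo$ defined there from $\chi,\mu,\lambda$, and put
\[
V_1=V[G][L][g].
\]
From now on $Z$, $S$, $\qo$, $d_\zeta$ and $\dot Y_\zeta$ refer to the lock $L$. In $V_1$, $\kappa$ is inaccessible, $\lambda^{<\mu}=\lambda$ and $2^\lambda=\theta$.

\begin{lemma}\label{lem:lift}
In $V_1$, each $j_k$ extends to an elementary embedding $j_k\colon V[G][L]\to M_k$ such that:
\begin{enumerate}
\item $M_k$ contains $L$ and $g$, and is closed under $\lambda$-sequences in $V_1$.
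\item Every element of $M_k$ has the form $j_k(\psi)(j_k[\lambda])$, where $\psi\in V[G][L]$ is a function on $\power_\kappa(\lambda)^V$. In particular, $j_k[\theta]$ is cofinal in $j_k(\theta)$ and $|j_k(\lambda)|=\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j=j_k\colon V\to M$. Since $\po$ is $\kappa$-c.c., $M[G]$ is closed under $\lambda$-sequences in $V[G]$. So it computes $\lo$ correctly, and stage $\kappa$ of $j(\po)$ is $\lo*\dot\qo$. Since $\lo$ adds no $\lambda$-sequences and $\qo$ is $\theta$-c.c., $M[G][L][g]$ is closed under $\lambda$-sequences in $V_1$.

The members of $\dom(j(\varphi))$ above $\kappa$ are greater than $\theta$. Hence the rest of $j(\po)$ is $\theta$-strategically closed in $M[G][L][g]$, and therefore in $V_1$. As counted in $V_1$, it has at most $|j(2^\kappa)|=\theta$ dense subsets in $M[G][L][g]$. Build a generic $G'\in V_1$ for it, and lift $j$ to $V[G]$ by setting $j(G)=G*L*g*G'$.

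Every dense open subset of $j(\lo)$ in $M[j(G)]$ has the form $j(\psi)(j[\lambda])$, where $\psi\in V[G]$ lists $\lambda$ dense open subsets of $\lo$. Their intersection is dense, so it contains an initial segment of $L$. Thus the images of the initial segments of $L$ generate a generic filter over $M[j(G)]$, and $j$ lifts to $V[G][L]$. The target model is contained in $V_1$ and has all its $\lambda$-sequences of ordinals, which gives clause 1. Clause 2 is inherited from the original ultrapower.
\end{proof}

We fix in $V[G]$ names for a choice of such extensions, for all $k\in I$.

\section{Opening the lock}\label{sec:open}

Work in $V_1$. Our aim is to lift the embeddings $j_k$ through $g$, by forcing which adds no $\lambda$-sequences. For $k\in I$, define
\begin{align*}
m_k&=\bigcup j_k[g],\qquad z_k=\bigcup\{j_k(u)\colon u\in Z\},\\
\Lambda_k&=\{z\in j_k(Z)\colon z\subseteq z_k\text{, and }z\not\subseteq j_k(u)\text{ for all }u\in Z\}.
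\end{align*}
In Case A, $\Lambda_k=\{\sup j_k[\lambda]\}$. In Case B, $\Lambda_k=\{j_k[v]\colon v\subseteq\lambda,\ |v|\geq\kappa\}$. In both cases $\Lambda_k$ belongs to $M_k$, and has size less than $j_k(\kappa)$ there. The first coordinate of $m_k$ is undefined at every pair $(\beta,z)$ with $z\in\Lambda_k$.

For $\xi<\theta$ we have $|\qo_\xi|\leq\lambda$ and $m_k\uhr j_k(\xi)=\bigcup j_k[g\cap\qo_\xi]$. So for each $\rho<j_k(\theta)$, the pair $m_k\uhr\rho$ belongs to $M_k$ and has size less than $j_k(\mu)$ there. Forcing statements about conditions of $j_k(\qo)$ are always evaluated in $M_k$.

\begin{lemma}[The Extension Lemma]\label{lem:ext}
Fix $k\in I$, omit it from the notation, and write $j(L)=\la(d^*_\sigma,\dot Y^*_\sigma)\colon\sigma\in j(S)\ra$. Let $\rho<j(\theta)$, and let $q\in j(\qo)_\rho$ include $m\uhr\rho$. If $\rho\in j(S)$, assume also that $q\Vdash\Lambda\subseteq\dot Y^*_\rho$. Then for every $\xi<\theta$ with $\rho\leq j(\xi)$, some flat condition of $j(\qo_\xi)$ includes $q\cup(m\uhr j(\xi))$.
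\end{lemma}

\begin{proof}
Let $R\in M$ be the set of rows of $m\uhr j(\xi)$. It is the union of the sets $j(a^p)$ for flat $p\in g\cap\qo_\xi$, so $\dom(d^*_\sigma)\subseteq R$ for all $\sigma\in R\cap j(S)$. Fix $y\in M$ evading $j(L\uhr\xi)$. Obtain $q'\in M$ from $q\cup(m\uhr j(\xi))$ by setting
\[
x^{q'}(\beta,z)=y(\beta)\qquad(\beta\in R\setminus\rho,\ z\in\Lambda).
\]
These entries were undefined, and $q'$ has size less than $j(\mu)$ in $M$. By Lemma \ref{lem:Q}(2), it suffices to show that $q'$ is a condition.

We check by induction on $\sigma\in j(S)\cap j(\xi)$ that (a) or (b) holds for each $z$ which is $\sigma$-closed in $q'$. For $\sigma<\rho$ this is true because $q'\uhr\rho=q$. Suppose $\sigma\geq\rho$. Then $\sigma\in R$ and $z\subseteq z_k$. There are three possibilities.
\begin{itemize}
\item $z\notin\Lambda$. Then there is a flat $p\in g\cap\qo_\xi$ with $\sigma\in j(a^p)$ and $z\subseteq j(u^p)$. So $z$ is $\sigma$-closed in the condition $j(p)\subseteq q'$, and $q'$ inherits (a) or (b) from $j(p)$.
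\item $z\in\Lambda$ and $\sigma>\rho$. Then $y$ disagrees with $d^*_\sigma$ at some $\beta\in\dom(d^*_\sigma)\setminus\rho$. Since $\beta\in R\setminus\rho$, (a) holds.
\item $z\in\Lambda$ and $\sigma=\rho$. Then (b) holds by the assumption on $q$.\qedhere
\end{itemize}
\end{proof}

\begin{definition}[The key forcing]
A condition $s\in\ko$ consists of an ordinal $\hgt(s)\in\theta\setminus S$, a set $\dom(s)\subseteq I$ of size at most $\lambda$, and, for each $k\in\dom(s)$, a flat condition $s(k)\in j_k(\qo_{\hgt(s)})$ which includes $m_k\uhr j_k(\hgt(s))$.

We put $s\leq s'$ if $\hgt(s)\leq\hgt(s')$, $\dom(s)\subseteq\dom(s')$, and $s(k)\subseteq s'(k)$ for all $k\in\dom(s)$.
\end{definition}

By Lemma \ref{lem:ext}, a condition can be extended to any greater height outside $S$, and to any larger domain of size at most $\lambda$. For a new coordinate, apply the lemma with $\rho=0$.

\begin{lemma}\label{lem:bounds}
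Let $\mathcal F\subseteq\ko$ be directed and of size at most $\lambda$. Let $\zeta=\sup_{s\in\mathcal F}\hgt(s)$ and $J=\bigcup_{s\in\mathcal F}\dom(s)$.
\begin{enumerate}
\item If $\zeta\notin S$, then $\mathcal F$ has an upper bound of height $\zeta$.
\item If $\zeta\in S$, and for each $k\in J$ there is $s\in\mathcal F$ with $s(k)\Vdash\Lambda_k\subseteq j_k(\dot Y_\zeta)$, then $\mathcal F$ has an upper bound of height $\zeta+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k\in J$, and let $\rho=\sup_{s\in\mathcal F}j_k(\hgt(s))\leq j_k(\zeta)$. The family $\{s(k)\colon s\in\mathcal F,\ k\in\dom(s)\}$ belongs to $M_k$, is directed, and has size less than $j_k(\mu)$ there. By Lemma \ref{lem:Q}(3), it has an upper bound $q\in j_k(\qo)_\rho$. Since $\mathcal F$ is directed, $m_k\uhr\rho\subseteq q$.

Suppose that $\rho\in j_k(S)$. Heights lie outside $S$, so the supremum is not attained, and $\cf(\zeta)=\cf(\rho)=\chi$. The same is true of $\zeta$ in $V[G][L]$, and $\chi<\kappa$. Hence $\rho=j_k(\zeta)$ and $\zeta\in S$. So we are in the situation of clause 2, and $q$ forces $\Lambda_k\subseteq j_k(\dot Y_\zeta)=\dot Y^*_\rho$.

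Thus Lemma \ref{lem:ext} applies to $q$ in either case. Use it at each $k\in J$, with $\xi=\zeta$ for clause 1 and $\xi=\zeta+1$ for clause 2.
\end{proof}

\begin{corollary}\label{cor:K}
$\ko$ is $\chi$-directed closed, $\theta$-distributive and $\theta^+$-c.c. In particular, it preserves cofinalities.
\end{corollary}

\begin{proof}
A supremum of fewer than $\chi$ heights is not in $S$. So Lemma \ref{lem:bounds}(1) gives the directed closure.

For the distributivity, fix $s\in\ko$ and a sequence of $\lambda$ dense open sets. Pass to an extension of $V_1$ with a club $E$ as in Lemma \ref{lem:L}. The conditions with height in $E$ are dense. An increasing sequence of fewer than $\theta$ of them belongs to $V_1$, so it has an upper bound with height in $E$ by Lemma \ref{lem:bounds}(1). Hence some extension of $s$ lies in all the given dense open sets. This conclusion is absolute to $V_1$.

Finally, $|j_k(\qo_\xi)|\leq\theta$ for $\xi<\theta$, and $\theta^\lambda=\theta$. By the $\Delta$-system lemma, among any $\theta^+$ conditions there are two of the same height which agree on their common domain. Their union is a condition.
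\end{proof}

Let $K\subseteq\ko$ be generic over $V_1$, and let $V_2=V_1[K]$. This is our final model. Let $H_k$ be the filter on $j_k(\qo)$ generated by the conditions $s(k)$ for $s\in K$.

\begin{lemma}\label{lem:generic}
$H_k$ is generic over $M_k$, and $j_k[g]\subseteq H_k$.
\end{lemma}

\begin{proof}
Let $A\in M_k$ be a maximal antichain of $j_k(\qo)$. By the chain condition and Lemma \ref{lem:lift}(2), $A\subseteq j_k(\qo_\xi)$ for some $\xi<\theta$. Extend a given condition to some $s$ with $\hgt(s)\geq\xi$ and $k\in\dom(s)$. Inside $j_k(\qo_{\hgt(s)})$, we can strengthen $s(k)$ to a flat condition above a member of $A$. So $H_k$ meets $A$ by density. The second assertion holds because the heights of members of $K$ are unbounded in $\theta$.
\end{proof}

Therefore, in $V_2$, each $j_k$ lifts to $j_k\colon V_1\to M_k[H_k]$. For a cardinal $\nu\in[\kappa,\lambda]$, let
\[
W_k^\nu=\{A\subseteq\power_\kappa(\nu)\colon j_k[\nu]\in j_k(A)\},\qquad W_k=W_k^\lambda .
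\]
The models $V_1$ and $V_2$ have the same functions from $\power_\kappa(\lambda)$ into $V_1$. So $W_k^\nu$ is a normal measure on $\power_\kappa(\nu)$ in $V_2$. Also $U_k\subseteq W_k$, and by Lemma \ref{lem:lift}(2) the ultrapower embedding of $W_k$ extends $j_k$.

The last lemma of this section lets us tell these measures apart.

\begin{lemma}\label{lem:block}
In $V_2$, let $J\subseteq I$ have size at most $\lambda$. For $k\in J$, let $c_k\colon\Lambda_k\to{}^\kappa2$ be a function in $M_k$. Then there is $\xi<\theta$ such that
\[
j_k(X_{\xi+\beta})(z)=c_k(z)(\beta)\qquad\text{for all }k\in J,\ z\in\Lambda_k,\ \beta<\kappa .
\]
\end{lemma}

\begin{proof}
The sequence $\la c_k\colon k\in J\ra$ is in $V_1$, so we may argue by density. Since $L$ is generic, there are unboundedly many $\xi<\theta$ with $[\xi,\xi+\kappa]\cap S=\emptyset$. Extend a given condition to some $s$ which has such a height $\xi$ and satisfies $J\subseteq\dom(s)$. For $k\in J$ let $\rho=j_k(\xi)+\kappa$, and add to $s(k)\cup(m_k\uhr\rho)$ the entries
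\[
x(j_k(\xi)+\beta,z)=c_k(z)(\beta)\qquad(\beta<\kappa,\ z\in\Lambda_k).
\]
The interval $[j_k(\xi),\rho]$ is disjoint from $j_k(S)$. So the result is a condition in $j_k(\qo)_\rho$ to which Lemma \ref{lem:ext} applies. Extend all coordinates to height $\xi+\kappa$. Since $j_k(\xi+\beta)=j_k(\xi)+\beta$, the resulting condition forces the conclusion.
\end{proof}

\section{Classifying the normal measures}\label{sec:class}

In Case A let $\nu=\lambda$. In Case B let $\nu$ be any cardinal in $[\kappa,\lambda]$. The main result of this section is the following.

\begin{theorem}\label{thm:class}
In $V_2$, the family $\la W_k^\nu\colon k\in I\ra$ lists all the normal measures on $\power_\kappa(\nu)$, without repetitions.
\end{theorem}

Work in $V_2$. A normal measure $W$ on $\power_\kappa(\nu)$ induces a $\kappa$-complete ultrafilter $D_W$ on $Z$, as follows. In Case A, $D_W$ is the image of $W$ under $w\mapsto\sup w$. In Case B, $D_W=\{Y\subseteq Z\colon Y\cap\power_\kappa(\nu)\in W\}$. Since $W$ extends the club filter, in both cases
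\begin{equation}\label{eq:club}
\{z\in Z\colon F[z]\subseteq z\}\in D_W\qquad\text{for every }F\colon\lambda\to\mu .
\end{equation}
For $k\in I$ and $z\in\Lambda_k$, let $D_{k,z}=\{Y\subseteq Z\colon z\in j_k(Y)\}$. The ultrafilter induced by $W_k^\nu$ is $D_{k,z}$, where $z=\sup j_k[\lambda]$ in Case A and $z=j_k[\nu]$ in Case B. If $k\neq k'$, then Lemma \ref{lem:block}, applied to two different constant functions, shows that $D_{k,z}\neq D_{k',z'}$ for all $z$ and $z'$. So there are no repetitions in Theorem \ref{thm:class}.

\begin{lemma}[The Separation Lemma]\label{lem:sep}
Let $J\subseteq I$ have size at most $\lambda$, and let $W$ be a normal measure on $\power_\kappa(\nu)$ which differs from $W_k^\nu$ for all $k\in J$. Then there is $T\subseteq Z$ such that $T\notin D_W$, and $\Lambda_k\subseteq j_k(T)$ for all $k\in J$.
\end{lemma}

\begin{proof}
We may assume that $J\neq\emptyset$.

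\emph{Case A.} We use Solovay's lemma: for regular $\lambda$, there is a set $\Sigma\subseteq\power_\kappa(\lambda)$ which belongs to every normal measure and on which $w\mapsto\sup w$ is injective (\cite{Sol}; see also \cite[Chapter 4]{GolBook}). For $\lambda=\kappa$, take $\Sigma=\kappa$.

Write $J=\{k_\alpha\colon\alpha<\lambda\}$ and choose $A_\alpha\in W\setminus W_{k_\alpha}$. Then
\[
A=\{w\in\Sigma\colon w\in A_\alpha\text{ for all }\alpha\in w\}
\]
belongs to $W$. By fineness, $A\notin W_k$ for all $k\in J$. So $T=Z\cap\{\sup w\colon w\in\Sigma\setminus A\}$ belongs to each $D_{W_k}$, which means that $\Lambda_k\subseteq j_k(T)$. No $w\in A$ has $\sup w\in T$, so $T\notin D_W$.

\emph{Case B.} We first note that $2^\kappa=2^\lambda=\theta$ holds in $V_2$ and in each $M_k$. Indeed, the functions $\la X_\beta(\{\alpha\})\colon\alpha<\kappa\ra$, for $\beta<\theta$, are pairwise distinct by the genericity of $g$. Also, every subset of $Z$ has a $\qo_\xi$-name in $V[G]$ for some $\xi<\theta$, so by the genericity of $L$ it is one of the sets $Y_\zeta$. Both lists are computed from $L,g\in M_k$.

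Consequently, there are injections $c_k\colon\Lambda_k\to{}^\kappa2$ in $M_k$, for $k\in J$, with pairwise disjoint ranges. To make the ranges disjoint, fix distinct $t_k\in{}^\kappa2$ and interleave $t_k$ with the values of some injection in $M_k$. Let $\xi$ be given by Lemma \ref{lem:block}. Define $c\in{}^\kappa2$ by letting $c(\beta)$ be the value that $X_{\xi+\beta}$ takes on a set in $D_W$, and put
\begin{align*}
A=\{z\in Z\colon{}&z\cap\kappa\in\kappa,\ \ |z|\leq2^{|z\cap\kappa|},\\
&\text{and }X_{\xi+\beta}(z)=c(\beta)\text{ for all }\beta\in z\cap\kappa\}.
\end{align*}
The ultrapower by $W$ is closed under $\nu$-sequences, so it satisfies $\nu\leq2^\kappa$. Together with normality, this gives $A\in D_W$.

Suppose that $k\in J$ and $z=j_k[v]\in\Lambda_k\cap j_k(A)$. Then $z\cap j_k(\kappa)=v\cap\kappa$ is an ordinal, and $\kappa\leq|z|\leq2^{|v\cap\kappa|}$ in $M_k[H_k]$. Since $\kappa$ is inaccessible, $v\cap\kappa=\kappa$. By the choice of $\xi$, it follows that $c_k(z)=c$. So there is at most one such pair $(k,z)$.

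If there is such a pair, then $D_{k,z}\neq D_W$. To see this, consider the set of $\alpha<\lambda$ for which $\{w\in Z\colon\alpha\in w\}$ has measure one. This set is $v$ for $D_{k,z}$, and it is $\nu$ for $D_W$. So equality would imply $v=\nu$, and then $W=W_k^\nu$. We may therefore shrink $A$, keeping it in $D_W$, so that $z\notin j_k(A)$. Now $T=Z\setminus A$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
We work in $V[G]$ with the $\chi$-closed poset $\lo*\dot\qo*\dot\ko$. Suppose that a condition $r_0$ forces that $\dot W$ is a normal measure on $\power_\kappa(\nu)$ which differs from every $W_k^\nu$. Let $\dot x$ name the function which sends $\beta<\theta$ to the value that $X_\beta$ takes on a set in $D_W$.

We construct an increasing sequence of conditions $r_i=(\ell_i,\dot p_i,\dot s_i)$, for $i<\chi$. Let $\xi_i$ denote the length of $\ell_i$. At limit stages we take upper bounds. Given $r_i$, we choose $r_{i+1}$, a value $\varepsilon_i<2$, and a $\qo(\ell_{i+1})$-name $\dot T_i$ consisting of pairs $(\check z,p)$ with $z\in Z$, such that:
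\begin{enumerate}[label=(\roman*)]
\item $r_{i+1}$ forces that $\dot x(\xi_i)=\varepsilon_i$ and $(\dot T_i)_g\notin D_W$.
\item $(\ell_{i+1},\dot p_{i+1})$ forces that $\dot s_{i+1}(k)\Vdash\Lambda_k\subseteq j_k(\dot T_i)$ for all $k\in\dom(\dot s_i)$.
\item $(\ell_{i+1},\dot p_{i+1})$ forces that $\xi_i<\hgt(\dot s_{i+1})<\xi_{i+1}$.
\end{enumerate}

To see that this is possible, take a generic $L*g*K$ containing $r_i$. Apply Lemma \ref{lem:sep} in the extension to $J=\dom(s_i)$, obtaining a set $T$. By distributivity $T\in V_1$. By the chain condition, $T$ has a $\qo_\xi$-name $\dot T_i$ of the required form for some $\xi<\theta$. This name has size at most $\lambda$, so it lies in $V[G]$. For each $k\in J$ we have $\Lambda_k\subseteq j_k(T)$, so there is $s^k\in K$ with $s^k(k)\Vdash\Lambda_k\subseteq j_k(\dot T_i)$. The sequence $\la s^k\colon k\in J\ra$ is in $V_1$. By distributivity, $K$ contains a condition $s$ which, for each $k\in J$, either extends $s^k$ or is incompatible with it. So $s$ extends every $s^k$, and we may assume that $\hgt(s)>\xi_i$.

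Let $\varepsilon_i=x(\xi_i)$. Choose a condition above $r_i$ in the generic which forces the statements in (i), and whose third coordinate is interpreted as an extension of $s$. Then strengthen its first two coordinates within $L*g$, so that they force the statement in (ii) and decide the height of the third coordinate. Finally, lengthen the lock within $L$ beyond this height and beyond $\xi$. This gives $r_{i+1}$.

Having built the sequence, let $\zeta=\sup_{i<\chi}\xi_i$. By (iii), the ordinals $\xi_i$ are strictly increasing, so $\cf(\zeta)=\chi$. Extend $\bigcup_{i<\chi}\ell_i$ to a system $\ell$ of length $\zeta+1$ by putting $\zeta$ into $S$ and setting
\[
d_\zeta=\{(\xi_i,\varepsilon_i)\colon i<\chi\},\qquad\dot Y_\zeta=\bigcup_{i<\chi}\dot T_i .
\]
By Lemma \ref{lem:glue}(2), $\ell\in\lo$. Since $\chi<\mu$, $\ell$ forces that the conditions $\dot p_i$ have an upper bound $\dot p$. The condition $(\ell,\dot p)$ forces that the $\dot s_i$ form a chain whose heights have supremum $\zeta$. By (ii) and the inclusions $\dot T_i\subseteq\dot Y_\zeta$, it also forces the hypothesis of Lemma \ref{lem:bounds}(2). Let $\dot s$ name an upper bound of this chain. Then $(\ell,\dot p,\dot s)$ extends every $r_i$.

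Consider an extension by a generic containing $(\ell,\dot p,\dot s)$. By (i) and $\kappa$-completeness,
\[
\{z\in Z\colon X_\beta(z)=d_\zeta(\beta)\text{ for all }\beta\in\dom(d_\zeta)\}\in D_W .
\]
By \eqref{eq:lock} and \eqref{eq:club}, it follows that $Y_\zeta\in D_W$. But by (i), $Y_\zeta$ is the union of $\chi<\kappa$ sets, none of which belongs to $D_W$. This is a contradiction.
\end{proof}

We now return to the original ground model.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $2^\lambda>\lambda^+$, first force with $\Add(\lambda^+,1)$. This adds no $\lambda$-sequences, so every normal measure $U\in V$ on $\power_\kappa(\lambda)$ remains one, and its new ultrapower embedding extends the old one.

Let $I$ be the set of pairs $(U,\eta)$, where $U\in V$ is a normal measure on $\power_\kappa(\lambda)$ and $\eta<\tau(U)$. Put $U_{(U,\eta)}=U$, and force with
\[
\fo*\dot\po*\dot\lo*\dot\qo*\dot\ko .
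\]
Use Case A if GCH holds and $\lambda$ is regular, and Case B otherwise. Let $U^*_\eta=W_{(U,\eta)}$. A measure cannot lift two different measures of $V$, so clauses 1 and 2 follow from Theorem \ref{thm:class}.

We have seen that every factor is $\chi$-directed closed and preserves the cardinals in $[\kappa,\lambda^+]$, and that under GCH every factor preserves cofinalities. In Case A, GCH holds in $V_1$, and so it holds in $V_2$ at all cardinals up to and including $\lambda$. If in addition the values of $\tau$ are at most $\lambda^{++}=\theta^+$, then $|I|\leq\theta^+$. So $\ko$ is a $\theta^+$-c.c.\ poset of size at most $\theta^+$, and it preserves GCH above $\lambda$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:notGCH}]
Use Case B with $|I|=\tau$, and apply Theorem \ref{thm:class} to each $\nu$. The equality $2^\kappa=\lambda^+$ was noted in the proof of Lemma \ref{lem:sep}.
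\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:number}]
Let $\lambda'=\lambda^{<\kappa}$. We recall why projection is a bijection from the normal measures on $\power_\kappa(\lambda')$ to those on $\power_\kappa(\lambda)$. Fix a bijection $b\colon\lambda'\to\power_\kappa(\lambda)$, and define $\psi\colon\power_\kappa(\lambda)\to\power_\kappa(\lambda')$ by
\[
\psi(w)=\{\alpha<\lambda'\colon b(\alpha)\subseteq w\text{ and }|b(\alpha)|<|w\cap\kappa|\}.
\]
If $j$ is the ultrapower embedding of a normal measure of either kind, then $j(\psi)(j[\lambda])=j[\lambda']$. So taking images under $\psi$ inverts the projection.

Now apply Theorem \ref{thm:main} to $\lambda'$, assigning $\tau$ to one measure and $0$ to the rest. The equality $\lambda^{<\kappa}=\lambda'$ still holds in the extension, so projection is a bijection there too.
\end{proof}

We will use the following consequence of Hamkins' gap forcing theorem \cite{HamGap}: if $W$ is a normal measure on a cardinal in an extension of $V$ by $\Add(\omega,1)$ followed by an $\omega_2$-closed forcing, then $W\cap V\in V$. In particular, such an extension has no new measurable cardinals.

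\begin{proof}[Proof of Corollary \ref{cor:above}]
Add a Cohen real, and then perform Laver's preparation \cite{Lav}, starting above $\omega_2$. This forcing has size $\delta$, so $\kappa$ remains measurable. It makes the supercompactness of $\delta$ indestructible by $\delta$-directed closed forcing. Now apply Theorem \ref{thm:main} with $\lambda=\kappa$ and $\chi=\delta$, assigning $|\tau|$ to one measure and $0$ to the rest. By Hamkins' theorem, no measurable cardinal appears between $\delta$ and $\kappa$.
\end{proof}

\section{Measures with the same ultrapower}\label{sec:same}

Let $\kappa$ be measurable, and let $t\colon\kappa\to\kappa$ satisfy $1\leq t(\alpha)\leq\alpha^+$ for all $\alpha$. Kaplan's splitting forcing $\so_t$ consists of the functions $p$ such that $\dom(p)$ is a set of inaccessibles below $\kappa$ which is nonstationary in every inaccessible, and $p(\alpha)<t(\alpha)$ for $\alpha\in\dom(p)$. It is ordered by inclusion. It preserves $\kappa$ and $\kappa^+$, and it preserves all cardinals if GCH holds up to and including $\kappa$ \cite[Section 1]{Kap}.

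We need its fusion property \cite[Lemma 1.3]{Kap}: given $p\in\so_t$ and dense open sets $\la D_\alpha\colon\alpha<\kappa\ra$, there is $q\geq p$ such that, for club many $\alpha<\kappa$, the set
\[
\{r\in\so_t\uhr(\alpha+1)\colon r\cup(q\uhr(\alpha,\kappa))\in D_\alpha\}
\]
is dense above $q\uhr(\alpha+1)$.

The next lemma and its proof are Kaplan's \cite[Sections 2 and 4]{Kap}. We repeat the argument because we need it without GCH, and for functions $t$ which are not canonical.

\begin{lemma}\label{lem:split}
After forcing with $\Add(\omega,1)*\dot\so_t$, every normal measure on $\kappa$ lifts a normal measure $U\in V$. The lifts of $U$ are in bijection with the ordinals below $j_U(t)(\kappa)$. They share one ultrapower, and their embeddings extend $j_U$.
\end{lemma}

\begin{proof}
After the Cohen real is added, $U$ generates a normal measure. Let $j$ be its ultrapower embedding, which extends $j_U$, and let $M$ be the target model. Let $\Gamma\subseteq\so_t$ be generic. For $\eta<j(t)(\kappa)\leq\kappa^+$, let $\Gamma_\eta$ be the filter generated by the conditions $j(p)\cup\{(\kappa,\eta)\}$, for $p\in\Gamma$. These are conditions because $\kappa\notin\dom(j(p))$.

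Let $D\in M$ be dense open in $j(\so_t)$, and apply fusion to a sequence representing $D$. We obtain $q\in\Gamma$ above which the conditions $p$ with $j(p)\cup\{(\kappa,\eta)\}\in D$ are dense. So $\Gamma_\eta$ is generic over $M$, and $j$ lifts to the ultrapower embedding of a normal measure $U_\eta$, with target $M[\Gamma_\eta]$. The filters $\Gamma_\eta$ differ only at the coordinate $\kappa$, so these targets coincide.

Let $e_\eta\in V$ be the $\eta$-th canonical function, and put $A_\eta=\{\alpha\colon(\bigcup\Gamma)(\alpha)=e_\eta(\alpha)\}$. Then $A_\eta\in U_{\eta'}$ if and only if $\eta=\eta'$. If $p\in\Gamma$ and $j(p)\cup\{(\kappa,\eta)\}\Vdash\kappa\in j(\dot B)$, then the set of $\alpha$ with $p\cup\{(\alpha,e_\eta(\alpha))\}\Vdash\alpha\in\dot B$ includes a member of $U$, and its intersection with $A_\eta$ is contained in $B$. Hence $U\cup\{A_\eta\}$ generates $U_\eta$.

Finally, let $W$ be any normal measure on $\kappa$ in the extension. By Hamkins' theorem, $U=W\cap V\in V$. Let $\eta=j_W(\bigcup\Gamma)(\kappa)$, so $\eta<j_W(t)(\kappa)\leq\kappa^+$. Then $A_\eta\in W$, and $\{\alpha\colon e_\eta(\alpha)<t(\alpha)\}\in U$. Thus $\eta<j_U(t)(\kappa)$ and $W=U_\eta$.
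\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:same}]
As before, first arrange $2^\kappa=\kappa^+$ without adding $\kappa$-sequences. For each normal measure $U\in V$, put
\[
(\tau_0(U),\tau_1(U))=
\begin{cases}
(1,\tau(U))&\text{if }1\leq\tau(U)\leq\kappa^+,\\
(\tau(U),1)&\text{otherwise.}
\end{cases}
\]
Add a fast function $\varphi$. By Lemma \ref{lem:fast} with $\lambda=\kappa$, each $U$ has a lift $U'$ with $j_{U'}(\varphi)(\kappa)=\tau_1(U)$. Let $t(\alpha)=\varphi(\alpha)$ if this value is defined and lies in $[1,\alpha^+]$, and let $t(\alpha)=1$ otherwise.

Apply Theorem \ref{thm:main} over $V[\varphi]$, assigning $|\tau_0(U)|$ to each $U'$ and $0$ to all other normal measures. In the resulting model, every normal measure on $\kappa$ lifts some $U\in V$. Each $U$ has $|\tau_0(U)|$ lifts $W$, and they all satisfy $j_W(t)(\kappa)=\tau_1(U)$. Now apply Lemma \ref{lem:split} over this model. If GCH holds in $V$, then it holds up to and including $\kappa$ before this last step, so all cardinals are preserved.
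\end{proof}

We turn to the upper bound. It rests on a known fact (see \cite{GolUnique}), whose short proof we include.

\begin{lemma}\label{lem:ord}
If two $\sigma$-complete ultrafilters have the same ultrapower, then their embeddings agree on the ordinals.
\end{lemma}

\begin{proof}
Otherwise, let $\alpha$ be the least ordinal at which the embeddings of some such pair $U,W$ disagree. Then $\alpha$ is definable without parameters. So $j_U(\alpha)$ and $j_W(\alpha)$ satisfy the same definition in the common ultrapower, and they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
We may assume that there is a normal measure on $\power_\kappa(\lambda)$. Let $M$ be the common ultrapower. By Lemma \ref{lem:ord}, the embeddings $j_U$ have a common restriction $i$ to the ordinals. Since $M$ is closed under $\lambda$-sequences, it contains the full power set $P$ of $\power_\kappa(\lambda)$. Let $\mathcal B$ be the set of all bijections from $|P|^M$ onto $P$ which belong to $M$. As $i(\kappa)>\lambda$ is inaccessible in $M$,
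\[
|\mathcal B|\leq|i(\kappa)|\leq2^\lambda .
\]

The model $M$ is the only ultrapower by a normal measure on $\power_\kappa(\lambda)$, so $\mathcal B$ is definable from $\kappa$ and $\lambda$. Hence $j_U(\mathcal B)$ is defined in $M$ from $i(\kappa)$ and $i(\lambda)$ by a fixed formula. It is therefore a set $\mathcal B^*$ which does not depend on $U$, and $|\mathcal B^*|\leq|\mathcal B|^\lambda\leq2^\lambda$.

Fix $b\in\mathcal B$. For every normal measure $U$ and every $\alpha\in\dom(b)$,
\[
b(\alpha)\in U\iff i[\lambda]\in j_U(b)(i(\alpha)).
\]
So $U\mapsto j_U(b)$ is an injection from the set of normal measures into $\mathcal B^*$.
\end{proof}

\section{Open questions and concluding remarks}\label{sec:questions}

For $\lambda>\kappa$, Theorem \ref{thm:main} determines the number of lifts, but it does not make their ultrapowers equal. Theorem \ref{thm:bound} leaves room for the following.

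\begin{question}
Is it consistent that $\power_\kappa(\kappa^+)$ carries exactly two normal measures, and that they have the same ultrapower?
\end{question}

When $\kappa\leq\cf(\lambda)<\lambda$, only Case B is available. It preserves cofinalities over a model of GCH, but it makes $2^\kappa=\lambda^+$.

\begin{question}
Suppose that GCH holds, $\kappa$ is $\lambda$-supercompact, and $\kappa\leq\cf(\lambda)<\lambda$. Can one force a unique normal measure on $\power_\kappa(\lambda)$ while preserving cofinalities and GCH?
\end{question}

Finally, Theorem \ref{thm:notGCH} gives a unique normal measure on $\kappa$ together with $2^\kappa=\kappa^{++}$, over any model of GCH in which $\kappa$ is $\kappa^+$-supercompact. Over canonical inner models, much weaker hypotheses suffice \cite{FM,BG}. Our proof uses the closure of $M_k$ under $\lambda$-sequences to obtain the partial master conditions $m_k\uhr\rho$, so it does not settle the following, which is close to \cite[Question 5.2]{Kap}.

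\begin{question}
Can the same conclusion be forced over every model of GCH in which $\kappa$ is $(\kappa+2)$-strong?
\end{question}

\end{document}
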